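\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\Sp}{Sp}

\title{Random matrix statistics for points on covers of the line of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study simply branched degree $n$ covers of the affine line, totally ramified at infinity, over a fixed large finite field, as the genus $g$ goes to infinity. For every $n\geq3$, we show that their point counts over extensions of degree up to a given multiple of $g$ have the correlations predicted by random symplectic matrices. We also prove the moment conjecture of Conrey, Farmer, Keating, Rubinstein, and Snaith for their zeta functions, with a power saving. The main step is a vanishing theorem for the homology of Hurwitz spaces that is uniform over all symplectic coefficients.
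\end{abstract}
\maketitle

\section{Introduction}

There are two models for the points on a random curve over $\F_q$. When the genus is fixed and $q\to\infty$, Frobenius behaves like a random matrix \cite{KS}. When $q$ is fixed and the genus grows, the fibers of a map to the line often behave like independent random variables. This was shown for hyperelliptic curves \cite{KR}, trigonal curves \cite{Wood}, and superelliptic curves \cite{CWZ,YZ}, among others. Cheong, Wood, and Zaman \cite{CWZ} point out the lack of a general picture in the second regime.

In this paper, we show how the two models fit together for covers of arbitrary degree, over a fixed field. Fix $n\geq 3$, and let $\F_q$ have characteristic greater than $n$. Let $\cH_g(\F_q)$ be the set of isomorphism classes of degree $n$ maps $X\to\mathbb{P}^1$ over $\F_q$ that are simply branched over $\A^1$ and totally ramified over $\infty$, with $X$ a smooth, projective, geometrically connected curve of genus $g$. These covers have monodromy group $S_n$. We write $\langle\,\cdot\,\rangle_g$ for the average over $\cH_g(\F_q)$. The normalized Frobenius class $\Theta_X$ in $\USp(2g)$ satisfies
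$$
t_m(X):=\Tr\Theta_X^m=q^{-m/2}\bigl(q^m+1-\#X(\F_{q^m})\bigr).
$$

\begin{theorem}\label{T:points}
Let $k,K$ be positive integers. There is a $q_0(n,k,K)$ such that, for each fixed $q\geq q_0$, as $g\to\infty$,
$$
\sum_{1\leq m_1,\dots,m_k\leq Kg}\left|\langle t_{m_1}\cdots t_{m_k}\rangle_g-\int_{\USp(2g)}\Tr U^{m_1}\cdots\Tr U^{m_k}\,dU\right|=O(g^{k-1}).
$$
\end{theorem}

The low-lying zeros of the zeta function are measured by the statistics $\frac1{2g}\sum_{m\in\mathbb Z}\hat\phi(\frac m{2g})\Tr\Theta_X^m$. Theorem~\ref{T:points} shows that their joint moments agree with those for $\USp(2g)$ up to $O(1/g)$. Thus the Katz--Sarnak prediction holds for densities of any given level and any given compact Fourier support, once $q$ is large enough. Put $L_X(z)=\det(1-z\Theta_X)$, so that $z=1$ is the central point.

\begin{corollary}\label{C:nonvan}
For $K\geq2$ and $q\geq q_0(n,1,K)$, the proportion of $X\in\cH_g(\F_q)$ with $L_X(1)=0$ is at most $K^{-2}+O(1/g)$.
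\end{corollary}

The independent model enters through the lower order terms. For each place $v$ of $\A^1$, of norm $|v|$, choose a fiber independently as follows:
$$
\begin{cases}
\text{$n$ simple points, with Frobenius uniform in $S_n$,}&\text{with probability }\frac{|v|}{|v|+1},\\[2pt]
\text{a double point and $n-2$ others, with Frobenius uniform in $S_{n-2}$,}&\text{with probability }\frac{1}{|v|+1}.
\end{cases}
$$
This defines random point counts, with one point at infinity. Hence it defines random variables $t_m$ and a random power series $L(z)=\exp(-\sum t_mz^m/m)$. We write $\E$ for expectation in this model, and define $G$ and $A$ by
$$
G(z_1,\dots,z_k)=\E\prod_{j=1}^kL(z_j)=A(z_1,\dots,z_k)\prod_{i\leq j}(1-z_iz_j)^{-1}.
$$
The standard representation of $S_n$ is irreducible, nontrivial, and orthogonal. So $A$ is an Euler product that converges absolutely for $|z_j|<q^{1/6}$.

\begin{theorem}\label{T:moments}
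Let $k\geq1$. There are $\eta>0$ and $q_0$, depending on $n$ and $k$, such that for each fixed $q\geq q_0$, uniformly for $|z_j|=1$,
$$
\Bigl\langle\prod_{j=1}^kL_X(z_j)\Bigr\rangle_g=\sum_{I\subseteq\{1,\dots,k\}}G(z^I)\prod_{j\in I}z_j^{2g}+O(q^{-\eta g}).
$$
Here $z^I$ is obtained from $z$ by inverting the coordinates in $I$, and the singularities of the sum are removable.
\end{theorem}

This is the formula given by the recipe of \cite{CFKRS}. At the central point its main term is, as computed there, a polynomial in $g$ with leading term
$$
A(1,\dots,1)\,(2g)^{k(k+1)/2}\prod_{j=1}^k\frac{j!}{(2j)!}.
$$
In both theorems $q_0$ depends on the statistic. We do not obtain all moments, or all supports, over a single field.

For hyperelliptic curves, Rudnick \cite{Rud} found the average of $t_m$ for $m$ up to nearly $4g$, for every odd $q$. For large $q$, the hyperelliptic moments were obtained by Bergstr\"om, Diaconu, Petersen, and Westerland \cite{BDPW} together with Miller, Patzt, Petersen, and Randal-Williams \cite{MPPR}, and Wang \cite{Wang} treated ratios and low-lying zeros. Our passage from homology to zeta functions follows these papers. For $S_n$ number fields, one-level densities with small support are known for $n\leq5$, where the fields have parametrizations; see \cite{SST}. For general $n$, Landesman and Levy \cite{LL,LL2}, building on \cite{EVW}, found the stable homology of Hurwitz spaces with constant coefficients and used it to count covers.

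We need coefficients that grow with the genus. In Section~\ref{S:arcs} we show that homology in degree $i$, with any coefficients, can be computed from covers in which all but $O(i+1)$ branch points lie in a disc and join the same two sheets. In Section~\ref{S:hom} this lets us use the hyperelliptic theorem of \cite{MPPR} to prove our vanishing result, Theorem~\ref{T:vanish}. In Section~\ref{S:main} we estimate the averages of irreducible characters of $\USp(2g)$ in Theorem~\ref{T:main}, from which the results above follow.

\section{Arcs on a branched cover}\label{S:arcs}

Homology has rational coefficients. A complex is \emph{$d$-acyclic} if its reduced homology vanishes in degrees at most $d$; for $d=-1$ this means that it is nonempty. We write $B_m$ for the braid group and $c\subset S_n$ for the set of transpositions.

Let $\Sigma$ be a closed disc with $s\geq0$ holes. Fix a point $*$ on the outer boundary, a point $*_j$ on the boundary of the $j$th hole, and elements $\tau_j\in\{1,(12)\}$. Let $Y_b$ be the space of connected $n$-sheeted covers of $\Sigma$, simply branched at $b$ interior points, with numberings of the fibers over $*,*_1,\dots,*_s$ for which the monodromy around the $j$th hole is $\tau_j$. It is a finite covering space of the unordered configuration space $\Conf_b(\Sigma)$. Let $Y_b^w$ be the part with outer monodromy $w$. \emph{No constant below depends on $s$.}

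Fix $x\in c$ and a cover $y\in Y_b$. All arcs are embedded and contain no branch point in their interior. An \emph{$x$-arc} is an arc from $*$ to a branch point such that the loop following it around that point has monodromy $x$. A \emph{node} is an arc between two branch points such that the monodromy around the whole arc is trivial. Outside a node, the cover agrees with a cover that is unramified along the node. Therefore an $x$-arc remains an $x$-arc when it is slid across a node. Also, once a node has been cut out, a further cut from the boundary to that node does not disconnect the cover.

An \emph{obstacle} $O$ is the disjoint union of some nodes and a possibly empty tree meeting $\partial\Sigma$ exactly at $*$, such that the cover of $\Sigma\setminus O$ is connected. The tree may contain branch points. The monodromy group of $\Sigma\setminus O$ is transitive and generated by transpositions, so it is $S_n$. Let $b(O)$ be the number of branch points off $O$.

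We define two simplicial complexes, using isotopy classes in the surface cut along $O$. A simplex of $\cN(O)$ is a system of disjoint nodes. A simplex of $\cA(O)$ is a system of $x$-arcs that are disjoint except at $*$. In both cases we require the cover to remain connected after cutting along the system. As usual, isotopy classes disjoint from a system are identified with isotopy classes in the surface cut along it.

Put $R=n(n-1)+1$. The retraction in the next proof is a device of Putman \cite{Put}.

\begin{lemma}\label{L:nodes}
If $b(O)\geq(2R+1)(d+2)$, then $\cN(O)$ is $d$-acyclic.
\end{lemma}

\begin{proof}
Enlarge $\cN(O)$ to a complex $\cN^+$ by adding as vertices the discs containing exactly $R$ branch points. A simplex consists of a possibly empty simplex of $\cN(O)$, together with discs disjoint from it and from each other.

In such a disc, three of the $R$ local monodromies are equal. By Hurwitz moves we may take them to be the first three. The first two points are then joined by a node, and removing this node does not change the monodromy group of the disc. Choosing one such node in every disc gives a simplicial retraction $\cN^+\to\cN(O)$. So it suffices to show that $\cN^+$ is $d$-acyclic.

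Filter the augmented chain complex of $\cN^+$ by the number of nodes. The graded piece for a system $\sigma$ of nodes is the augmented chain complex of the complex of discs in the complement of $\sigma$, shifted by $|\sigma|$. On a compact connected surface with $m$ marked points, the complex of disjoint discs containing $R$ marked points each is $(\lfloor\frac{m+1}{2R-1}\rfloor-2)$-connected \cite{SW}. So the pieces with $|\sigma|\leq d+1$ have no homology in degrees at most $d$. The other pieces begin in degree at least $d+1$.
\end{proof}

Put $\kappa=2R+2$.

\begin{proposition}\label{P:arcs}
If $b(O)\geq\kappa(d+2)$, then $\cA(O)$ is $d$-acyclic.
\end{proposition}

\begin{proof}
First let $p$ be a vertex of $\cN(O)$. We claim that there is an $x$-arc $\gamma$ that ends at an endpoint of $p$ and is otherwise disjoint from $p$. Start with any arc to that endpoint. Drag $p$ around a loop, and let the arc be dragged along. This conjugates the monodromy of the arc by that of the loop. The complement of $O\cup p$ has monodromy group $S_n$, so we can obtain $x$. With Lemma~\ref{L:nodes}, this proves the case $d=-1$. We now induct on $d$.

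Consider the double complex spanned by pairs $(\sigma,\tau)$, where $\sigma$ is a system of $i+1$ nodes, $\tau$ is a system of $j+1$ $x$-arcs disjoint from $\sigma$, and the cover off $O\cup\sigma\cup\tau$ is connected. Here $i,j\geq-1$. Lemma~\ref{L:nodes}, applied to $O\cup\tau$, shows that the total homology vanishes in degree $d-1$. The other spectral sequence has
$$
E^1_{i,j}=\bigoplus_{|\sigma|=i+1}\tilde H_j(\cA(O\cup\sigma)).
$$
For $r\geq2$ we have $E^1_{r-1,d-r+1}=0$ by induction, since $2r\leq\kappa(r-1)$. Hence
$$
\bigoplus_p\tilde H_d(\cA(O\cup p))\longrightarrow\tilde H_d(\cA(O))
$$
is surjective. We show that it is zero by a version of Hatcher's surgery argument.

Let $z$ be a $d$-cycle in $\cA(O\cup p)$, and let $\gamma$ be as above. Represent the vertices of $z$ by actual arcs, disjoint whenever they lie in a common simplex, and crossing $\gamma$ transversely at distinct points. Suppose there is a crossing. Let $\alpha$ be the arc with the crossing nearest to $p$, and let $\gamma'$ be the part of $\gamma$ from that crossing to $p$. Slide $\alpha$ along $\gamma'$ and across $p$. We get an $x$-arc $\alpha'$ with one crossing fewer.

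Write $z=\alpha*u+v$, where $*$ is the join and $\alpha$ does not occur in $u$ or $v$. Then $u$ is a $(d-1)$-cycle of $\cA(O\cup\alpha\cup\gamma'\cup p)$. This obstacle contains only three more branch points than $O$, so by induction $u=\partial u'$ in this complex. Both $\alpha*u'$ and $\alpha'*u'$ are chains in $\cA(O\cup p)$. Taking the boundary of their difference shows that $z$ is homologous to $\alpha'*u+v$.

After finitely many steps the cycle does not cross $\gamma$. It then bounds the cone with vertex $\gamma$ in $\cA(O)$.
\end{proof}

We now turn this into a resolution. For $y\in Y_a$, let $yx\in Y_{a+1}$ be obtained by adding a branch point with monodromy $x$ in a collar next to $*$. Braiding the new points embeds $B_m$ in $\pi_1(Y_{a+m},yx^m)$. Form a category whose objects are the points of all the $Y_b$. A morphism $y\to y'$ is a homotopy class of paths from $yx^m$ to $y'$, modulo $B_m$. A \emph{module} is a functor from this category to $\Q$-vector spaces, and it gives a local system on each $Y_b$.

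Let $F_y=\Q[\operatorname{Hom}(y,-)]$. On $Y_{a+m}$ this local system is induced from the trivial representation of $B_m$. So for any local system $\mathcal V$,
\begin{equation}\label{E:shapiro}
H_*(Y_{a+m};F_y\otimes\mathcal V)=H_*(B_m;\mathcal V_{yx^m}).
\end{equation}

\begin{proposition}\label{P:res}
Choose integers $a_d\in\{\kappa(d+1),\kappa(d+1)+1\}$ for $d\geq0$. There is a complex of modules $P_\bullet\to\Q$, with $P_d$ a direct sum of modules $F_y$ for $y\in Y_{a_d}$, such that
$$
P_d\to\cdots\to P_0\to\Q\to0
$$
is exact on $Y_b$ whenever $b\geq a_d$.
\end{proposition}

\begin{proof}
We use the central stability complex; see \cite{Pat,Kra}. A system $\tau$ of $j$ arcs in the complex $\cA(\emptyset)$ of $y'\in Y_b$ is ordered by the directions of the arcs at $*$. Pulling its endpoints into the collar along the arcs gives a cover $y'\setminus\tau\in Y_{b-j}$ and a morphism $y'\setminus\tau\to y'$. For a module $M$, put
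$$
W_j(M)(y')=\bigoplus_{|\tau|=j}M(y'\setminus\tau)\qquad(j\geq0).
$$
The differential is the alternating sum of the maps that restore one arc. The functor $W$ is exact.

By Proposition~\ref{P:arcs}, $H_jW(\Q)$ vanishes on $Y_b$ for $b\geq\kappa(j+1)$. Now let $y\in Y_a$ and $m=b-a$. The space $W_j(F_y)(y')$ has as a basis the paths from $yx^m$ to $y'$ modulo $B_{m-j}$. So $W(F_y)(y')$ is a sum of copies of the complex with terms $\Q[B_m/B_{m-j}]$. This is the augmented chain complex of the arc complex of a disc with $m$ marked points, which is $(m-2)$-connected \cite[Proposition 7.2]{HW}. Thus $H_jW(F_y)$ vanishes on $Y_b$ for $b>a+j$.

Put $M_0=\Q$, and suppose inductively that $H_jW(M_d)$ vanishes on $Y_b$ for $b\geq\kappa(j+d+1)$. Let $M_d'\subseteq M_d$ agree with $M_d$ for $b\geq a_d$ and be zero otherwise. The case $j=0$ shows that $M_d'$ is generated on $Y_{a_d}$. Choose a surjection $P_d\to M'_d$ of the required form, and let $M_{d+1}$ be its kernel. By the long exact sequences, $H_jW(M_{d+1})$ vanishes wherever
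$$
H_jW(P_d),\qquad H_{j+1}W(M_d),\qquad W_{j+2}(M_d/M_d')
$$
all vanish. This holds for $b\geq\kappa(j+d+2)$, since then $b\geq a_d+j+2$.
\end{proof}

\section{Homology of Hurwitz spaces}\label{S:hom}

From now on $C$ denotes a large constant depending only on $n$, which may change from line to line.

For a partition $\lambda$, we write $|\lambda|$ for its size, $\ell(\lambda)$ for its length, and $S_\lambda$ for the Schur functor. For a symplectic space $H$, let $V_\lambda(H)\subseteq S_\lambda(H)$ be the subspace killed by all contractions. It is the irreducible representation of $\Sp(H)$ of highest weight $\lambda$ if $2\ell(\lambda)\leq\dim H$, and is zero otherwise. Let $\HH_h$ be the first homology of the double cover of a disc branched at $2h+1$ points. It is a symplectic representation of $B_{2h+1}$ of dimension $2h$. We use the following two results.

\begin{theorem}[\cite{LL}]\label{T:LL}
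Let $\Sigma$ be a disc. For $b$ large in terms of $n$ and $i$, every component of $Y_b$ maps to $\Conf_b(\Sigma)$ by an isomorphism on $H_i$.
\end{theorem}

For a disc and large $b$, the components are the spaces $Y_b^w$ with $\operatorname{sgn}w=(-1)^b$, by the theorem of Clebsch and Hurwitz; see \cite{Klu}.

\begin{theorem}[\cite{MPPR}]\label{T:MPPR}
There is an absolute integer $c_0\geq 1$ such that, for every partition $\mu$ and all $h\geq c_0(j+1)$, the map
$$
H_j(B_{2h+1};V_\mu(\HH_h))\to H_j(B_{2h+3};V_\mu(\HH_{h+1}))
$$
is an isomorphism. In particular, these groups vanish when $\ell(\mu)>c_0(j+1)$.
\end{theorem}

\subsection{Constant coefficients}
Stable homology over punctured surfaces is studied in \cite{LL2}. We need a range that does not depend on the number of holes, and so we give a proof.

\begin{proposition}\label{P:const}
Suppose $\operatorname{sgn}w=(-1)^b\prod_j\operatorname{sgn}\tau_j$ and $b\geq C(i+1)$. Then $H_i(Y_b^w)\to H_i(\Conf_b(\Sigma))$ is an isomorphism, and both spaces have dimension at most $2(s+1)^i$.
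\end{proposition}

\begin{proof}
The map $H_*(B_m)\to H_*(B_{m+1})$ is an isomorphism for $m\geq2$, and these groups are $\Q$ in degrees $0$ and $1$ and zero otherwise. By Proposition~\ref{P:res} and \eqref{E:shapiro}, the map $y\mapsto yx$ is therefore an isomorphism on $H_i$ in our range, for every $x\in c$. The homology of $\Conf_b(\Sigma)$ is stable for $b\geq2i$ \cite{Seg}. So we may pass to the direct limit under $y\mapsto y\prod_{x\in c}x^2$, which preserves $w$.

Join each $*_j$ to the outer boundary by a slit, with the slits disjoint and away from the collar. Stratify $\Conf_b(\Sigma)$ by the numbers of points on the slits. A stratum with $e$ points on slits is cooriented of codimension $e$, and is the product of a cell with the configuration space of $b-e$ points in a disc.

Transport the numbering from $*$ along the outer boundary and then along the left side of a slit. The slit then carries a word $(u,g_1,\dots,g_l)\in S_n\times c^l$. Here $u$ compares the transported numbering with the one at the hole, and the $g_i$ are the monodromies of the points on the slit, listed from the hole outwards. The remaining data is a cover of the disc, whose boundary monodromy is determined by $w$ and these words. In the limit this cover is connected. So Theorem~\ref{T:LL} shows that each collection of words gives one component, with the homology of $B_\infty$.

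The first page of the Gysin spectral sequence is thus $K(\Q[S_n])^{\otimes s}\otimes H_*(B_\infty)$, with the following notation. For a representation $V$ of $S_n$, we put $K_l(V)=V\otimes\Q[c]^{\otimes l}$ and
$$
\partial(u,g_1,\dots,g_l)=\sum_{i=1}^l(-1)^i\bigl[(u,g_1,\dots,g_{i-1},g_{i+1},\dots,g_l)-(g_iu,g_1^{g_i},\dots,g_{i-1}^{g_i},g_{i+1},\dots,g_l)\bigr].
$$
Superscripts denote conjugation, and the two terms record the $i$th point leaving the slit on either side. For $\Conf(\Sigma)$ itself, $K(\Q[S_n])$ is replaced by the complex with $\Q$ in each degree $l\geq0$ and zero differential. This gives the dimension bound. It remains to see that the augmentation from $K(\Q[S_n])$ to that complex is a quasi-isomorphism.

We use an averaging argument of Etingof and Gra\~na \cite{EG}. Put
$$
\theta(u,g_1,\dots,g_l)=\frac1{|c|}\sum_{t\in c}(u,t,g_1,\dots,g_l).
$$
Then $\partial\theta+\theta\partial$ is the action of $|c|^{-1}\sum_{t\in c}t-1$ on the factor $V$. If $V$ is irreducible and nontrivial, this is a nonzero scalar, so $K(V)$ is exact. For the trivial representation the term $i=1$ vanishes, so $K(\Q)=\Q\oplus K(\Q[c])[1]$. Both $\Q[S_n]$ and $\Q[c]$ contain the trivial representation once. The claim follows by induction on the degree.
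\end{proof}

\subsection{Symplectic coefficients}
Now let $\Sigma$ be a disc, let $w$ be an $n$-cycle, and let $b=2g+n-1$. Write $Z_g=Y_b^w$. The covering surfaces have genus $g$ and one boundary circle, and their first homology is a symplectic local system $\HH$ on $Z_g$. The map $y\mapsto yx^2$ from $Z_g$ to $Z_{g+1}$ comes with an isometric embedding of these local systems.

\begin{theorem}\label{T:vanish}
We have $H_i(Z_g;V_\lambda(\HH))=0$ whenever $\min(g,|\lambda|)\geq C(i+1)$.
\end{theorem}

We first show that a nonzero group persists in all larger genera. We then bound the homology of tensor powers in large genus.

\begin{lemma}\label{L:persist}
If $g\geq C(i+1)$ and $H_i(Z_g;V_\lambda(\HH))\neq0$, then $H_i(Z_{g'};V_\lambda(\HH))\neq0$ for all $g'\geq g$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{P:res} with every $b-a_d$ odd, and put $a=a_{i+1}$. By \eqref{E:shapiro}, homology in degree $i$ is computed by a spectral sequence whose terms are homology groups of $B_{2h+1}$, at covers $yx^{2h+1}$ with $2h+1=b-a_d$ and $d\leq i+1$. Over the disc containing the last $2h+1$ branch points, such a cover consists of $n-2$ discs and a surface of genus $h$ with one boundary circle. Hence
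$$
\HH=\HH_h\oplus E,\qquad \dim E=2g-2h\leq a,
$$
where the sum is orthogonal and $B_{2h+1}$ acts trivially on $E$.

By the symplectic branching rule, each $V_\mu(\HH_h)$ occurring in $V_\lambda(\HH)$ has $\ell(\mu)\geq\ell(\lambda)-a$. So Theorem~\ref{T:MPPR} and our hypothesis give $\ell(\lambda)\leq a+c_0(i+1)$. Taking $C$ large, every $h$ that occurs is then at least $\ell(\lambda)$ and at least $c_0(i+3)$.

We next show that stabilization is an isomorphism on $H_j(B_{2h+1};S_\mu(\HH_h))$ for $j\leq i+1$ and $\mu\subseteq\lambda$. Filter $S_\mu(\HH_h)$ by the common kernels of all $(e+1)$-fold contractions. The $e$th graded piece is the sum of the constituents $V_\nu$ with $|\nu|=|\mu|-2e$. By Littlewood's restriction rule, their multiplicities do not depend on $h\geq\ell(\mu)$. Isometric embeddings commute with contractions, so they are injective on graded pieces. The map on each graded piece is therefore isomorphic to a sum of the standard maps $V_\nu(\HH_h)\to V_\nu(\HH_{h+1})$. Vanishing of relative homology is preserved under extensions, so Theorem~\ref{T:MPPR} gives the claim.

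Adding two branch points attaches two bands to the covering surface. The new homology is spanned by the old homology and two curves in $\HH_{h+1}$. Thus the induced map on the quotients $E=\HH/\HH_h$ is surjective, and hence an isomorphism. For $\nu\subseteq\lambda$, the subspace $\HH_h$ gives a filtration of $S_\nu(\HH)$ that is compatible with stabilization and has associated graded $\bigoplus_\mu S_\mu(\HH_h)\otimes S_{\nu/\mu}(E)$. Comparing the spectral sequences, we obtain
$$
H_i(Z_g;S_\nu(\HH))\cong H_i(Z_{g+1};S_\nu(\HH))\qquad(\nu\subseteq\lambda),
$$
and likewise in all larger genera. Littlewood's rule expresses these $S_\nu$ in terms of the $V_\nu$ by a unitriangular matrix independent of the genus. So $\dim H_i(Z_{g'};V_\lambda(\HH))$ is constant for $g'\geq g$.
\end{proof}

\begin{lemma}\label{L:tensor}
For $g$ large in terms of $n$, $i$, and $r\geq1$, we have $\dim H_i(Z_g;\HH^{\otimes r})\ll_{n,i}r^{5i}\,r!!$.
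\end{lemma}

\begin{proof}
Regard $Z_g$ as a complex manifold of dimension $b$ parametrizing covers of $\C$. On $\C\times Z_g$, let $\mathcal S$ be the direct image of $\Q$ from the universal curve, modulo constants. On each copy of $\C$, its only compactly supported cohomology is $H^1_c=\HH$. By Poincar\'e duality and the K\"unneth formula,
$$
H_i(Z_g;\HH^{\otimes r})=H_c^{2b+r-i}(\C^r\times Z_g;\mathcal S^{\boxtimes r}).
$$
Stratify by the partition of $\{1,\dots,r\}$ into blocks of equal coordinates, and by which blocks lie at branch points. A stratum with $s$ blocks, of which $e$ are branched, is smooth of dimension $b+s-e$. It contributes its homology in degree
$$
j=i+2s-2e-r.
$$

The stratum fibers over the ordered configuration space of $s$ points in $\C$. Up to homotopy, the fiber is a space $Y^w_{b-e}$ for a disc with $s$ holes, modulo the finite group of renumberings at the holes. Our coefficients come from a representation of that group. By Proposition~\ref{P:const}, the homology of the fiber in the relevant degrees is that of $\Conf_{b-e}(\Sigma)$ tensored with the invariants of this representation. An unbranched block of size one has no invariants, and an unbranched block of size two has a one-dimensional space of invariants.

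So on a contributing stratum, the number $s_1$ of blocks of size one is at most $e$. Let $t$ be the sum of $(\text{size}-2)$ over the blocks of size at least three. Then $r=2s-s_1+t$, and so $0\leq j\leq i-e-t$. It follows that at most $2e+3t\leq3i$ indices lie outside unbranched pairs. There are $O_i(r^{3i}r!!)$ such strata, and on each of them the invariants have dimension at most $n^{3i}$.

The base is, up to homotopy, an iterated bundle of wedges of circles, so it has a cell model with at most $s^{2p}$ cells of dimension $p$. By the dimension bound in Proposition~\ref{P:const}, each stratum contributes $O_{n,i}(r^{2i})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:vanish}]
Suppose that $g\geq C(i+1)$ and that the group is nonzero. Put $l=|\lambda|$, and take $r>l$ with $r\equiv l\pmod 2$. In genus at least $r$, the multiplicity of $V_\lambda$ in $\HH^{\otimes r}$ is at least
$$
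\binom rl(r-l-1)!!\gg_l r^{l/2-1}\,r!!.
$$
Lemmas~\ref{L:persist} and~\ref{L:tensor} now give $r^{l/2-1}\ll_{n,i,l}r^{5i}$. Letting $r\to\infty$, we conclude that $l\leq10i+2$.
\end{proof}

\section{Main Theorem}\label{S:main}

Let $\chi_\lambda$ be the character of $V_\lambda$. For $g\geq\ell(\lambda)$, the value $\chi_\lambda(\Theta_X)$ is a polynomial in the $t_m$ that does not depend on $g$ \cite{KT}. It has degree $|\lambda|$ when $t_m$ is given degree $m$. Let $T_\lambda$ be the expectation of this polynomial in the independent model. Let $\Lambda_k$ be the set of partitions with $\lambda_{k+1}\leq k$.

\begin{theorem}\label{T:main}
Let $k,K\geq1$. There are $\eta>0$ and $q_0$, depending on $n,k,K$, such that the following holds for each fixed $q\geq q_0$. Uniformly for $\lambda\in\Lambda_k$, we have $T_\lambda=O(q^{-\eta|\lambda|})$. If also $\ell(\lambda)\leq g$ and $|\lambda|\leq Kg$, then
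$$
\langle\chi_\lambda(\Theta_X)\rangle_g=T_\lambda+O(q^{-\eta g}).
$$
\end{theorem}

\subsection{Notation}
Implied constants may now depend on $n,k,K,q$, but not on $g$ or $\lambda$, and we assume $g$ is large. We keep $b=2g+n-1$. Our covers have no automorphisms, because $S_n$ has trivial center. So they have a fine moduli scheme $\cH_g$, finite \'etale over $\Conf_b(\A^1)$ over $\mathbb Z[1/n!]$; see \cite{RW}. Its degree is at most $|c|^b$, and $Z_g$ is a finite covering space of $\cH_g(\C)$.

The \emph{type} of a cover at a place $v$ records whether $v$ is branched, together with the conjugacy class of Frobenius on the unramified points of the fiber.

\subsection{Lemmas}

\begin{lemma}\label{L:trace}
Let $S\subset\A^1_{\F_q}$ be a reduced divisor of degree $s$, and let $U=\Conf_{d}(\A^1\setminus S)$. Let $\mathcal F$ be a lisse sheaf on $U$, pure of weight zero. Suppose that $\mathcal F_{\bar\F_q}$ extends to a lisse sheaf on the configuration space defined by a lift of $S$ to the Witt vectors of $\bar\F_q$. If the resulting complex local system has no homology in degrees less than $i_0$, then
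$$
\Bigl|\sum_{u\in U(\F_q)}\Tr(\mathrm{Frob}_u\mid\mathcal F)\Bigr|\leq4^{d+s}\operatorname{rank}(\mathcal F)\,q^{d-i_0/2}.
$$
\end{lemma}

\begin{proof}
The ordered configuration space is the complement of a relative normal crossings divisor in a smooth proper scheme over the Witt vectors. Ramification along this divisor is tame, since its generic points have characteristic zero. So the special and generic fibers have the same cohomology, as in \cite[Proposition 7.7]{EVW}. By Poincar\'e duality, $H_c^{2d-i}(U_{\bar\F_q},\mathcal F)=0$ for $i<i_0$.

Sorting the points and punctures by real part, and then by imaginary part, divides $U(\C)$ into at most $4^{d+s}$ cells. So the total Betti number is at most $4^{d+s}\operatorname{rank}\mathcal F$. The lemma follows from the trace formula and Deligne's bound on weights.
\end{proof}

\begin{lemma}\label{L:local}
There is a $\delta\in(0,1)$, depending only on $n$, with the following property for $q$ large in terms of $n$. We have $\#\cH_g(\F_q)=(q^b-q^{b-1})(1+O(q^{-2\delta g}))$. For any set $S$ of places of $\A^1$ of total degree at most $g$, the proportion of covers with prescribed types at $S$ is the probability of those types in the independent model, plus $O(q^{-2\delta g})$.
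\end{lemma}

\begin{proof}
Let $e$ be the total degree of the places that are required to be branched, and let $U=\Conf_{b-e}(\A^1\setminus S)$. For $v\in S$, let $E_v$ be the \'etale scheme over the residue field, of degree $n$ or $n-2$, that the type prescribes. Let $Y\to U$ parametrize covers with the prescribed branching at $S$, together with an isomorphism from $E_v$ to the unramified part of the fiber at each $v\in S$. This map is finite \'etale of degree at most $C^g$. The number of covers we want is $\#Y(\F_q)/\prod_v\#\operatorname{Aut}E_v$.

Over $\bar\F_q$ the extra data are just numberings, so $Y$ lifts to characteristic zero. Up to homotopy, $Y(\C)$ is covered by a space $Y^w_{b-e}$ of Section~\ref{S:arcs}. Finite coverings are surjective on rational homology, so Proposition~\ref{P:const} shows that $H_i(Y(\C))=H_i(U(\C))$ for $C(i+1)\leq g$. Apply Lemma~\ref{L:trace} to the direct image of the constant sheaf on $Y$, modulo constants. We get
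$$
\#Y(\F_q)=\#U(\F_q)+O(C^gq^{b-g/C}).
$$
The number $\#U(\F_q)$ is the coefficient of $u^{b-e}$ in $\frac{1-qu^2}{1-qu}\prod_{v\in S}(1+u^{\deg v})^{-1}$. Moving the contour to $|u|=q^{-1/2}$ gives
$$
\#U(\F_q)=q^{b-e}(1-q^{-1})\prod_{v\in S}\frac{|v|}{|v|+1}+O(C^gq^{b/2}).
$$
Finally, $1/\#\operatorname{Aut}E_v$ is the proportion of permutations in the prescribed class. We divide by the count for $S=\emptyset$, and take $q$ large enough to absorb $C^g$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

First suppose $|\lambda|\leq\delta g$. We have
$$
t_m(X)=-q^{-m/2}\sum_{a\in\F_{q^m}}\bigl(\#\{P\in X(\F_{q^m})\text{ above }a\}-1\bigr).
$$
So a monomial of degree $r\leq\delta g$ in the $t_m$ is a sum of $q^r$ terms. Each term is bounded by $n^rq^{-r/2}$ and depends only on the types at places of total degree at most $r$. By Lemma~\ref{L:local}, the average of the monomial differs from its expectation by $O(C^rq^{r/2-2\delta g})$.

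The absolute values of the coefficients of the polynomial $\chi_\lambda$ sum to at most $C^{|\lambda|}$. Indeed, by \cite{DS} this polynomial has $L^2$ norm $1$ when the $t_m$ are independent Gaussians of variance $m$, with mean $0$ for odd $m$ and $-1$ for even $m$. The bound follows by expanding in Hermite polynomials. So for large $q$,
\begin{equation}\label{E:small}
\langle\chi_\lambda\rangle_g=T_\lambda+O(q^{-\delta g})\qquad(|\lambda|\leq\delta g).
\end{equation}

Next suppose $\delta g/2\leq|\lambda|\leq Kg$. As $\lambda\in\Lambda_k$, the representation $V_\lambda$ embeds in a tensor product of $k$ symmetric powers and $k$ exterior powers, of total degree $|\lambda|$. Hence $\dim V_\lambda\leq2^{(4k+K)g}$. Apply $V_\lambda$ to the first cohomology of the universal curve, normalize to weight zero, and push forward to $\Conf_b(\A^1)$. The homology of the resulting complex local system is a summand of $H_*(Z_g;V_\lambda(\HH))$. Theorem~\ref{T:vanish} and Lemma~\ref{L:trace} give
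\begin{equation}\label{E:large}
\langle\chi_\lambda\rangle_g\ll C^g2^{(4k+K)g}q^{-\delta g/C}\ll q^{-\eta'g}\qquad(\delta g/2\leq|\lambda|\leq Kg)
\end{equation}
for large $q$, where $0<\eta'\leq\delta$ does not depend on $q$.

Given $\lambda$ of large size, both estimates apply in the auxiliary genus $\lceil|\lambda|/\delta\rceil$. They give $T_\lambda\ll q^{-\eta'|\lambda|}$. The theorem now follows with $\eta=\delta\eta'$, from \eqref{E:small} if $|\lambda|\leq\delta g$ and from \eqref{E:large} otherwise. \qed

\subsection{Proof of Theorem~\ref{T:points} and Corollary~\ref{C:nonvan}}

Encode $\lambda$ by the set of $g$ distinct positive integers $e_i=\lambda_i+g+1-i$. The empty partition corresponds to $\{1,\dots,g\}$. The numerator in the Weyl character formula for $\chi_\lambda$ is $\det(\sin e_i\theta_j)$. So multiplication by $\Tr U^m=\sum_j2\cos m\theta_j$ is a signed sum of \emph{moves}, each replacing one element $e$ of the set by $e'=e+m$ or $e'=|e-m|$. Terms with a zero or repeated element vanish. A pair $(e,e')$ arises from at most two values of $m$.

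Write $\prod_j\Tr U^{m_j}=\sum_\lambda N(\mathbf m,\lambda)\chi_\lambda(U)$, so that $N(\mathbf m,\emptyset)$ is the Haar integral. After $k$ moves with all $m_j\leq Kg$, at most $k$ elements exceed $g$. So the partitions that occur lie in $\Lambda_k$ and have $|\lambda|\leq kKg$. There are $O(g^{2k})$ of them.

Suppose $\lambda\neq\emptyset$. The symmetric difference of its set with $\{1,\dots,g\}$ has at least two elements, and each must appear among the $2k$ numbers $e,e'$ of the moves. Every other number appears an even number of times. So there are at most $k-1$ distinct other numbers, each of size $O(g)$. Hence $\sum_{\mathbf m}|N(\mathbf m,\lambda)|\ll g^{k-1}$, uniformly in $\lambda$. By Theorem~\ref{T:main}, with $kK$ in place of $K$, the sum in Theorem~\ref{T:points} is
$$
\ll g^{k-1}\Bigl(\sum_\lambda q^{-\eta|\lambda|}+g^{2k}q^{-\eta g}\Bigr)\ll g^{k-1}.
$$

For the corollary, put $N=Kg$. The function $\frac1N\sum_{|m|\leq N}(1-\frac{|m|}N)e^{im\theta}$ is nonnegative and equals $1$ at $\theta=0$. For $m\geq1$, the Haar integral of $\Tr U^m$ is $-1$ if $m$ is even and at most $2g$, and is zero otherwise. By Theorem~\ref{T:points}, the sum of this function over the $2g$ eigenangles of $\Theta_X$ has average
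$$
\frac{2g}N-\frac2N\sum_{j=1}^g\Bigl(1-\frac{2j}N\Bigr)+O(1/g)=\frac2{K^2}+O(1/g).
$$
The eigenvalue $1$ has even multiplicity, so this sum is at least $2$ whenever $L_X(1)=0$. \qed

\subsection{Proof of Theorem~\ref{T:moments}}

Put
$$
D(z)=\prod_{i<j}(z_i-z_j)\prod_{i\leq j}(1-z_iz_j)=\det\bigl(z_j^{k-i}-z_j^{k+i}\bigr).
$$
For $\lambda$ with $\lambda_1\leq k$, let $\lambda'$ be the conjugate partition and put $f_i=\lambda_i'+k-i$. The dual Cauchy identity for symplectic groups (see \cite{BG}) and the Weyl character formula give
\begin{equation}\label{E:cauchy}
D(z)\prod_{j=1}^kL_X(z_j)=\sum_{\lambda_1\leq k,\ \ell(\lambda)\leq g}(-1)^{|\lambda|}\chi_\lambda(\Theta_X)\det\bigl(z_j^{f_i}-z_j^{2g+2k-f_i}\bigr).
\end{equation}
Letting $g\to\infty$ coefficient by coefficient gives an identity of power series whose coefficients are polynomials in the $t_m$. Its expectation in the independent model is
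$$
D(z)G(z)=\sum_{\lambda_1\leq k}(-1)^{|\lambda|}T_\lambda\det\bigl(z_j^{f_i}\bigr).
$$
By Theorem~\ref{T:main}, this series converges for $|z_j|\leq2$ when $q$ is large.

Now average \eqref{E:cauchy}, with $\frac12\leq|z_j|\leq2$. Replace each $\langle\chi_\lambda\rangle_g$ by $T_\lambda$, and add the terms with $\ell(\lambda)>g$. By Theorem~\ref{T:main}, the total error is $O(C_k^gq^{-\eta g})$, where $C_k$ depends only on $k$. This is $O(q^{-\eta g/2})$ for large $q$. Expand each determinant according to the set $I$ of columns in which the second monomial is chosen. Since $D(z^I)=(-1)^{|I|}D(z)\prod_{j\in I}z_j^{-2k}$, we obtain
$$
D(z)\Bigl(\Bigl\langle\prod_jL_X(z_j)\Bigr\rangle_g-\sum_IG(z^I)\prod_{j\in I}z_j^{2g}\Bigr)=O(q^{-\eta g/2}).
$$

Every determinant in the extended sum is a Laurent polynomial divisible by $D$. So the expression in parentheses is holomorphic. Choose radii $\frac12<r_j<1<R_j<2$ that are all distinct and such that no two have product $1$. Then $D$ does not vanish where $|z_j|\in\{r_j,R_j\}$ for all $j$. We divide by $D$ there and apply the maximum principle in each variable. This gives the theorem, with $\eta/2$ in place of $\eta$. \qed

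\end{document}
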